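# The regularity of tangent cones: from factorial to Fibonacci exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rossi, Trung and Valla bounded the regularity of the tangent cone of a $d$-dimensional local ring by a polynomial of degree $3(d-1)!-1$ in any extended degree. We lower this degree to $2^{d-1}$ for all local rings, and to the Fibonacci number $F_{d+1}$ for rings containing a field. Gorenstein examples show that $F_{d+1}$ is optimal for $d=2,3$, and that the degree must always be at least $3^{(d-1)/3}$. The method also lowers the exponent $2^{n-2}$ in the classical regularity bound for homogeneous ideals to $F_{n-1}$.

## 1. Introduction

Let $(A,\mathfrak m)$ be a Noetherian local ring of dimension $d\ge2$ with infinite residue field. Let $G=\bigoplus\mathfrak m^n/\mathfrak m^{n+1}$, and write
$$\ell(A/\mathfrak m^{n+1})=\sum_{i=0}^d(-1)^ie_i\binom{n+d-i}{d-i}\quad(n\gg0),\qquad e=e_0.$$
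An *extended degree* [DGV] is a numerical function on finitely generated $A$-modules such that:

1. $D(M)=D(M/H^0_{\mathfrak m}(M))+\ell(H^0_{\mathfrak m}(M))$.
2. $D(M)\ge D(M/xM)$ if $\operatorname{depth}M>0$ and $x\in\mathfrak m$ is generic, that is, its class lies in a suitable nonempty open subset of $\mathfrak m/\mathfrak m^2$.
3. $D(M)=e(M)$ if $M$ is Cohen–Macaulay.

Fix one, and put $D=D(A)$ and $I=D-e$.

### Previous results

Rossi, Trung and Valla [RTV, Theorems 3.3 and 4.1] proved
$$\operatorname{reg}G\le e^{(d-1)!-1}(e^2+eI+2I-e)^{(d-1)!}-I,$$
together with bounds for $|e_i|$ of degree $3\cdot i!-i$ in $D$. Linh [Li] and Dung and Hoa [DH1] extended the regularity bound to modules and good filtrations. For $G$, [DH1, Theorem 1.5] gives $(D+1)^{3(d-1)!-1}-d$. To my knowledge the exponent $3(d-1)!-1$ has not been improved.

Dung and Hoa [DH2, Theorem 2.2] later proved $\operatorname{reg}G\le(\max_i|e_i|+1)^{2^d}-2$, which involves all the Hilbert coefficients. For the maximal ideal of a Cohen–Macaulay ring, a case they single out, their Question 2.4 asks whether $\operatorname{reg}G<(e+1)^{2^d}$ and $|e_i|<(e+1)^{2^i}$.

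### New results

**Theorem A.** *Put $\sigma=\binom e2+D$. Then*
$$\operatorname{reg}G\le\sigma^{2^{d-2}}-1,\qquad |e_i|\le2\sigma^{2^{i-1}}\quad(1\le i\le d).$$

For a Cohen–Macaulay ring $2\sigma=e(e+1)$, so this answers both parts of that case of the question affirmatively.

Our main result goes further. Let $F_0=0$, $F_1=1$ and $F_{n+1}=F_n+F_{n-1}$.

**Theorem B.** *If $A$ contains a field, then*
$$\operatorname{reg}G\le\big(2^{d^2+d+6}D\big)^{F_{d+1}}.$$
*If $A$ is also Cohen–Macaulay, then $\operatorname{reg}G\le(28de)^{F_{d+1}}$.*

Let $\kappa_d$ be the largest product of integers $\ge2$ with sum $d$. Then $\kappa_d\ge3^{(d-1)/3}$.

**Theorem C.** *Fix $d\ge2$ and a field $k$. There is a constant $C_d$ such that, for all large $N$, some complete Gorenstein local $k$-algebra of dimension $d$ has $e\le C_dN$ and $\operatorname{reg}G\ge N^{\kappa_d}$.*

The exponents of $D$ compare as follows.

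| $d$ | 2 | 3 | 4 | 5 | 6 | 7 |
|---|---|---|---|---|---|---|
| [RTV], [DH1] | 2 | 5 | 17 | 71 | 359 | 2159 |
| Theorem A | 2 | 4 | 8 | 16 | 32 | 64 |
| Theorem B | 2 | 3 | 5 | 8 | 13 | 21 |
| Lower bound (Theorem C) | 2 | 3 | 4 | 6 | 9 | 12 |

Thus, for rings containing a field, the optimal exponent grows exponentially in $d$, at a rate between $1.44$ and $1.62$. We do not determine it for $d\ge4$, and we do not prove Theorem B in mixed characteristic.

For a homogeneous ideal generated in degrees $\le a$ in $n\ge3$ variables, the known general regularity bound is $a^{2^{n-2}}$ [CD], refining work of Galligo, Giusti and Caviglia–Sbarra [CS]. Our method lowers this exponent as well.

**Theorem D.** *Such an ideal has regularity at most $(20000a)^{F_{n-1}}$.*

### Conventions

For a finitely generated graded module $M$, we write $H^i(M)$ for local cohomology at the irrelevant ideal, and $\operatorname{end}$ for the top nonzero degree. We freely use the standard regularity inequalities for short exact sequences and truncations. A linear form $z$ is *filter-regular* if $0:_Mz$ has finite length. In that case [E, Proposition 20.20] gives
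$$\operatorname{reg}M=\max\{\operatorname{end}H^0(M),\ \operatorname{reg}M/zM\}.\tag{1}$$
Nonpositive powers of an ideal mean the unit ideal.

## 2. Proof of Theorem A

Put $A_d=A$. For $k=d,\dots,1$ define
$$w_k=\ell(H^0_{\mathfrak m}(A_k)),\qquad B_k=A_k/H^0_{\mathfrak m}(A_k),\qquad A_{k-1}=B_k/x_{d-k+1}B_k,$$
where $x_{d-k+1}\in\mathfrak m$ is generic. In particular it is superficial and regular on $B_k$.

For any quotient $B$ of $A$ and any $x\in\mathfrak m$,
$$\ell(\mathfrak m^nB/\mathfrak m^{n+1}B)\le\ell\big((\mathfrak m^{n+1}B:x)/\mathfrak m^{n+1}B\big)=\ell\big(B/(xB+\mathfrak m^{n+1}B)\big).\tag{2}$$
Equality holds for $n\gg0$ if $x$ is superficial and regular. Hence $\ell(A_0)=e$, and the axioms give
$$e+w_1+\dots+w_d\le D.\tag{3}$$

For integers $a_1\ge\dots\ge a_s\ge0$ with $s\ge1$, put
$$\Phi(n)=\sum_{i=1}^{\min(s,n+1)}\binom{n-i+1+a_i}{n-i+1},\qquad\text{so that}\qquad\sum_{n\ge0}\Phi(n)z^n=\sum_{i=1}^s\frac{z^{i-1}}{(1-z)^{a_i+1}}.$$
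These Gotzmann representations are also used in [Bl] and [DH2]. The next lemma is classical.

**Lemma 2.1.** *Let $\Gamma$ be a standard graded algebra over a field whose Hilbert function $g$ eventually equals $\Phi$. Then $g(n)\ge\Phi(n)$ for all $n\ge0$, and $\operatorname{end}H^i(\Gamma)+i\le s-1$ for $i\ge1$.*

*Proof.* The second assertion is Gotzmann's regularity theorem [BH, Theorem 4.3.2].

We have $g(0)=\Phi(0)=1$. Suppose $g(n)<\Phi(n)$ with $n\ge1$. If $n\ge s$, the displayed sum is the $n$th Macaulay expansion of $\Phi(n)$. If $n<s$, its first $n$ terms are the expansion of $\Phi(n)-1$. In both cases Macaulay's theorem gives $g(n+1)\le g(n)^{\langle n\rangle}<\Phi(n+1)$. Iterating contradicts eventual equality. ∎

Let $h_k(n)=\ell(A_k/\mathfrak m^{n+1}A_k)$, and let $g_k$ be the Hilbert function of $\operatorname{gr}B_k$. We construct integers $0=s_{-1}<s_0=e\le s_1\le\dots\le s_d$ with the following property. Let $\Phi_k$ belong to the sequence having $s_l-s_{l-1}$ entries equal to $k-l$, for $0\le l\le k$. Then
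$$h_k(n)\le\Phi_k(n)+\#\{i:s_{k-1}<i\le s_k,\ i>n+1\},\quad\text{with equality for }n\gg0.\tag{4}$$

For $k=0$ the right side is $e$, so (4) holds. Assume (4) for $k-1$. By (2) and Lemma 2.1, $\Phi_{k-1}\le g_k\le h_{k-1}$, with equality in large degrees. Set
$$c=w_k+\sum_{n\ge0}\big(g_k(n)-\Phi_{k-1}(n)\big),\qquad s_k=s_{k-1}+c.$$
Then
$$h_k(n)\le w_k+\sum_{j\le n}g_k(j)\le c+\sum_{j\le n}\Phi_{k-1}(j),$$
with equality for $n\gg0$. The last expression equals the right side of (4), which completes the construction.

Moreover, (4) for $k-1$ gives
$$s_k-s_{k-1}\le w_k+\sum_{s_{k-2}<i\le s_{k-1}}(i-1)=w_k+\binom{s_{k-1}}2-\binom{s_{k-2}}2.$$
Summing and using (3), we obtain for $k\ge1$
$$s_k+w_{k+1}+\dots+w_d\le D+\binom{s_{k-1}}2\le\sigma^{2^{k-1}}.\tag{5}$$
The last inequality follows by induction, because $D+\binom\tau2\le\tau^2$ for $\tau\ge D$.

By [RTV, Propositions 3.1 and 3.2],
$$\operatorname{reg}G\le w_d+\max_{i\ge1}\{\operatorname{end}H^i(\operatorname{gr}B_d)+i\}.$$
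Lemma 2.1 and (5) now give $\operatorname{reg}G\le w_d+s_{d-1}-1\le\sigma^{2^{d-2}}-1$.

Expanding the generating function of $\Phi_d$ at $z=1$ gives
$$e_i=\sum_{l=0}^i(-1)^l\left[\binom{s_l}{i-l+1}-\binom{s_{l-1}}{i-l+1}\right].$$
Now use (5), $s_0^2\le2\sigma$ and $i-l+1\le2^{i-l}$:
$$|e_i|\le\sigma^{2^{i-1}}\left(\frac{2^{(i+1)/2}}{(i+1)!}+\sum_{m=1}^i\frac1{m!}\right)\le2\sigma^{2^{i-1}}.\qquad∎$$

## 3. Cutting by three linear forms

Let $S=k[X_1,\dots,X_d]$, with $k$ infinite and $d\ge3$. The usual regularity estimates remove one variable at a time. We instead regard an $S$-module as a module over a general polynomial subring in three variables. There regularity depends linearly on the degrees of the relations (Lemma 3.1), and generality controls the sum of those degrees (Lemma 3.2).

**Lemma 3.1.** *Let $T=k[x,y,z]$. Let $K$ be a graded submodule of rank $\lambda\ge1$ of $V=\bigoplus_{i=1}^\lambda T(-b_i)$, where all $b_i\ge0$. Suppose $K$ has homogeneous generators such that any $\lambda+2$ or fewer of them have degree sum at most $\tau$. Then $H^1(K)_j=0$ for $j>\tau-3$.*

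*Proof.* We use a complex that is exact off a finite set, as in [GLP]. Let $a_i$ be the generator degrees. On $\mathbb P^2$ put $\mathcal A=\bigoplus\mathcal O(-a_i)$ and $\mathcal V=\widetilde K^{**}\subseteq\widetilde V$. Then $\mathcal V$ is locally free, $\det\mathcal V=\mathcal O(v)$ with $v\le0$, and $\mathcal A\to\mathcal V$ is surjective off a finite set. If $\mathcal E$ is its kernel, then $H^1(K)_j$ embeds in $H^1(\mathcal E(j))$.

The Buchsbaum–Rim complex [La, Appendix B.2]
$$\mathcal C_3=\textstyle\bigwedge^{\lambda+2}\mathcal A\otimes\mathcal V^*(-v)\longrightarrow\mathcal C_2=(\bigwedge^{\lambda+1}\mathcal A)(-v)\longrightarrow\mathcal A\longrightarrow\mathcal V$$
is exact off that finite set. Let $\mathcal Z$ and $\mathcal B$ be the kernel and image of $\mathcal C_2\to\mathcal A$. Since $\mathcal C_2$ is a sum of line bundles, we have
$$H^1(\mathcal E(j))\twoheadleftarrow H^1(\mathcal B(j))\hookrightarrow H^2(\mathcal Z(j))\twoheadleftarrow H^2(\mathcal C_3(j)).$$
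The last group is dual to a sum of groups $H^0(\mathcal V(\tau'+v-j-3))$ with $\tau'\le\tau$. These vanish for $j>\tau-3$, since $\mathcal V\subseteq\widetilde V$. ∎

**Lemma 3.2.** *Let $N$ be a finitely generated graded $S$-module. There is a dense open set $U(N)$ of triples $(x,y,z)$ of independent linear forms with the following property. Put $J=(x,y,z)$ and $T=k[x,y,z]$. For every $t\in S_1$ and $i\ge0$, the map*
$$T_i\otimes_kN/JN\to T_i\otimes_kN/JN,\qquad w\otimes v\mapsto w\otimes t^iv,$$
*factors through the multiplication map $T_i\otimes_kN/JN\to J^iN/J^{i+1}N$.*

*Proof.* By generic freeness, the modules $N/(x,y,z)N$ form a flat family over a dense open set $U(N)$ of independent triples. Fix a triple in it. Let $O$ be the localization of $k[\epsilon_1,\epsilon_2,\epsilon_3]$ at the origin, and put
$$\mathcal N=(N\otimes_kO)/(x-\epsilon_1t,\ y-\epsilon_2t,\ z-\epsilon_3t).$$
Every graded piece of $\mathcal N$ is free over $O$. Hence
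$$(\epsilon)^i\mathcal N/(\epsilon)^{i+1}\mathcal N=k[\epsilon]_i\otimes_kN/JN.$$
For $w\in T_i$, the natural map $N\to\mathcal N$ sends $w(x,y,z)v$ to $w(\epsilon)t^iv$. It therefore induces the required map on $J^iN/J^{i+1}N$. ∎

For the rest of this section let $M=P/N$. Here $P$ is a free $S$-module of rank $n\ge1$ with basis in degrees $0,\dots,a$, the submodule $N$ is generated in degrees $\le a$, and $a\ge1$.

**Proposition 3.3.** *Let $(x,y,z)\in U(N)$, and suppose $z,y,x$ is a filter-regular sequence on $M$. Put*
$$M''=M/(y,z)M,\qquad\lambda=\ell(0:_{M''}x),\qquad\rho=\max\{a,\operatorname{reg}M''\}+2.$$
*Then $\operatorname{end}H^0(M)\le19d^4\lambda\rho$.*

*Proof.* **Step 1: the relations over $T$.** The module $P$ is free over $T$, possibly of infinite rank. Lift a homogeneous basis of $(N+JP)/JP$ to $N$, and extend it to a $T$-basis of $P$. This gives $T$-decompositions
$$P=P'\oplus P'',\qquad N=P'\oplus K,\qquad K\subseteq JP''.$$
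Thus $M=P''/K$, and
$$H:=K/JK=(N\cap JP)/JN=H_1(x,y,z;M).$$
This is an $S$-submodule of $N/JN$, of finite length by filter-regularity. So $K$ is finitely generated over $T$. Also $H^0(M)\subseteq H^0_J(M)\hookrightarrow H^1_J(K)$.

Let $\bar N=\ker(P/JP\to M/JM)$, so that $0\to H\to N/JN\to\bar N\to0$ is exact. The module $\operatorname{Tor}_1^{S/J}(\bar N,k)=\operatorname{Tor}_2^{S/J}(M/JM,k)$ lives in degrees $\le\rho$, by (1). Hence $H$ is generated over $S$ in degrees $\le\rho$.

**Step 2: the rank of $K$.** The map $K/(y,z)K\to P''/(y,z)P''$ has kernel $H_1(y,z;M)$, which has finite length. Its image is the minimal first syzygy of $M''$ over $k[x]$. Since $\operatorname{Tor}_1^{k[x]}(M'',k)=(0:_{M''}x)(-1)$, this image is free of rank $\lambda$, with basis in degrees $\le\rho$. In particular the fibre of $K$ at the prime $(y,z)$ has dimension $\lambda$, so $\operatorname{rank}K\le\lambda$.

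If $\lambda=0$, then $K=0$ and we are done. Otherwise lift that basis to $K$, and let $K'$ be the submodule it generates. Some $\lambda\times\lambda$ minor of the lifts is nonzero modulo $(y,z)$. Hence $\operatorname{rank}K=\lambda$, and projection to the corresponding coordinates gives
$$K'\subseteq K\subseteq V=\bigoplus_{i=1}^\lambda T(-b_i),\qquad0\le b_i<\rho.$$

**Step 3: an upper estimate.** Modulo $(y,z)$, the module $V/K'$ is the cokernel of an injective square matrix over $k[x]$ with columns of degree $\le\rho$. That cokernel vanishes in degrees $\ge\rho$. So for every graded quotient $C$ of $V/K'$, the truncation $C_{\ge\rho}$ is generated over $k[y,z]$ in degree $\rho$.

It follows that $\dim C_{\rho+s}/(s+1)$ is nonincreasing for $s\ge0$. Indeed, passing to an initial module reduces this to modules $(k[y,z]/\mathfrak b)(-\rho)$. For these the dimension is $s+1$ while $\mathfrak b_s=0$, and is nonincreasing afterwards.

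Put $\varphi(s)=\dim(V/K)_{\rho+s}/(s+1)$. This function is nonincreasing, and
$$\varphi(\rho)\le\lambda(2\rho+1)\le3\lambda\rho.$$
For $0\le r\le s$, apply the monotonicity to the quotient of $V$ by the submodule generated by the elements of $K$ of degree $\le\rho+r$. This gives
$$\dim(K/J^{s-r}K)_{\rho+s}\le(s+1)\big(\varphi(r)-\varphi(s)\big).\tag{6}$$

**Step 4: a lower estimate.** Let $s\ge1$, and put $\beta_s=\dim H_{\rho+s}$ and $m=\lfloor s/d\rfloor$. For $0\le i\le m$, every monomial of degree $s$ is divisible by some $X_l^i$. By Step 1,
$$H_{\rho+s}=\sum_{l=1}^dX_l^iH_{\rho+s-i}.$$
So some $t=X_l$ satisfies $\dim t^iH_{\rho+s-i}\ge\beta_s/d$.

The image of $T_i\otimes H$ in $J^iN/J^{i+1}N$ is the summand $J^iK/J^{i+1}K$. Lemma 3.2 therefore gives
$$\dim(J^iK/J^{i+1}K)_{\rho+s}\ge\binom{i+2}2\frac{\beta_s}d.$$
Sum over $i\le m$ and use $m+1\ge(s+1)/d$:
$$\dim(K/J^{m+1}K)_{\rho+s}\ge\frac{(s+1)^3}{6d^4}\,\beta_s.\tag{7}$$

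**Step 5: summation.** Since $d\ge3$, we have $m+1\le s-\lfloor s/2\rfloor$. Comparing (6) and (7) gives
$$(s+1)\beta_s\le6d^4\,\frac{\varphi(\lfloor s/2\rfloor)-\varphi(s)}{s+1}.$$
Sum over $s\ge2\rho$, writing each numerator as a sum of differences $\varphi(r)-\varphi(r+1)$. A given difference occurs only if $r\ge\rho$ and $r+1\le s\le2r+1$, so its total weight is at most $1$. Hence
$$\sum_{s\ge2\rho}(s+1)\beta_s\le6d^4\varphi(\rho)\le18d^4\lambda\rho.$$
The number $\beta_s$ counts the minimal generators of $K$ of degree $\rho+s$. So any $\lambda+2$ or fewer minimal generators have degree sum at most
$$3\rho(\lambda+2)+18d^4\lambda\rho\le19d^4\lambda\rho.$$
Lemma 3.1 finishes the proof. ∎

Now choose general coordinates $X_d,X_{d-1},\dots$ successively, and put
$$M^{(i)}=M/(X_{i+1},\dots,X_d)M,\qquad\rho_i=\max\{a,\operatorname{reg}M^{(i)}\}+2.$$
We may assume that $X_i$ is filter-regular on $M^{(i)}$, and that Proposition 3.3 applies to $M^{(i)}$ and $(X_{i-2},X_{i-1},X_i)$ for $i\ge3$. Indeed, each choice is subject to only finitely many nonempty open conditions.

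**Corollary 3.4.** *For $3\le i\le d$,*
$$\rho_i\le\max\{\rho_{i-1},\ 20i^4n\rho_1\cdots\rho_{i-2}\}.\tag{8}$$
*If $\rho_2\le\tau\le4860na$, then $\rho_d\le(4\tau)^{F_{d-3}}(19440na)^{F_{d-2}}$.*

*Proof.* We use the length estimates of [CS] and [CFN]. Put $W_i=H^0(M^{(i)})$ and
$$\lambda_i=\ell(0:_{M^{(i)}}X_i)=\ell(W_i/X_iW_i).$$
Since $X_i$ is regular on $M^{(i)}/W_i$, the module $W_i/X_iW_i$ embeds in $W_{i-1}$. Also $W_i$ has $\lambda_i$ generators over $k[X_i]$ and lives in degrees $0,\dots,\rho_i-1$. Thus $\lambda_i\le\ell(W_{i-1})$ and $\ell(W_i)\le\rho_i\lambda_i$.

As $\ell(W_0)\le n$, we get $\lambda_{i-2}\rho_{i-2}\le n\rho_1\cdots\rho_{i-2}$. Now (8) follows from (1) and Proposition 3.3.

Put $t_1=3a$, $t_2=\tau$, and $t_i=20i^4nt_1\cdots t_{i-2}$ for $i\ge3$. We have $\rho_1=a+2\le t_1$ and $t_2\le t_3=4860na\le t_4\le\cdots$. So (8) gives $\rho_i\le t_i$. For $i\ge4$,
$$4t_i=4\Big(\frac i{i-1}\Big)^4t_{i-1}t_{i-2}\le(4t_{i-1})(4t_{i-2}),$$
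which yields the last assertion. ∎

**Proof of Theorem D.** Extend the field so that it is infinite, and apply Corollary 3.4 to the quotient ring, with $P$ of rank one. In two variables a nonzero ideal generated in degrees $\le a$ has the form $f\mathfrak b$, where $\mathfrak b$ is the unit ideal or contains a regular sequence of two forms of degree $a-\deg f$. The quotient has regularity at most $2a-2$. So we may take $\tau=4a$, and the bound follows. ∎

## 4. Submodules of free modules

Let $R=k[[x_1,\dots,x_d]]$, with $k$ infinite, $d\ge2$ and maximal ideal $\mathfrak q$. Write $\operatorname{gr}E=\bigoplus\mathfrak q^jE/\mathfrak q^{j+1}E$, a module over $S=\operatorname{gr}R$.

**Proposition 4.1.** *Let $\Delta\ge2$ be an integer, let $L$ be a free $R$-module of rank $n\le\Delta$, and let $\mathfrak q^\Delta L\subseteq N\subseteq L$. Then $\operatorname{reg}\operatorname{gr}N\le(27\Delta)^{F_{d+1}}$.*

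*Proof.* Put
$$P=\bigoplus_{j\ge1}\mathfrak q^{j-\Delta}L/\mathfrak q^jL,\qquad M=\bigoplus_{j\ge1}\mathfrak q^{j-\Delta}L/(\mathfrak q^jL+\mathfrak q^{j-\Delta}N).$$
Let $X_i$ act as multiplication by $x_i$, raising $j$ by one. Then $P$ is $S$-free of rank $n\Delta\le\Delta^2$: a basis consists of a basis of $L$ placed in each degree $1,\dots,\Delta$. The kernel of $P\to M$ is generated in degrees $\le\Delta$. Reducing $M$ modulo a linear form gives the same construction in one variable fewer. We use the numbers $\rho_i$ of Section 3, with $a=\Delta$.

Set
$$M^\circ=M_{\ge\Delta}(\Delta)=\bigoplus_{j\ge0}\mathfrak q^jL/\mathfrak q^jN,\qquad Y=\bigoplus_{j\ge0}\mathfrak q^jL/\mathfrak q^{j+1}N.$$
There are exact sequences
$$0\to\operatorname{gr}N\to Y\to M^\circ\to0,\qquad0\to M^\circ_{\ge1}(1)\to Y\to\operatorname{gr}L\to0.\tag{9}$$
They show that $\operatorname{reg}\operatorname{gr}N\le\rho_d$.

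Suppose first that $d=2$. From $\mathfrak q^{j+\Delta}L\subseteq\mathfrak q^jN\subseteq\mathfrak q^jL$, the Hilbert polynomial of $\operatorname{gr}N$ is $n(j+1)+\gamma$ with $\gamma\le n\Delta$. On $\mathbb P^1$, the kernel of the surjection $(N/\mathfrak qN)\otimes\mathcal O\to\widetilde{\operatorname{gr}N}$ is $\bigoplus\mathcal O(-c_l)$, with $c_l\ge0$ and $\sum c_l=\gamma$. Hence $H^1(\operatorname{gr}N)_j=0$ for $j\ge\Delta^2$.

By (9), $H^0(M^\circ)_{j+1}=H^0(Y)_j$ surjects onto $H^0(M^\circ)_j$ for these $j$. Since $H^0(M^\circ)$ has finite length, it vanishes in degrees $\ge\Delta^2$. By (1),
$$\rho_2\le\Delta^2+\Delta+2\le2\Delta^2.$$

This settles $d=2$, and it also bounds $\rho_2$ for every $d$. For $d\ge3$, apply Corollary 3.4 with $\tau=2\Delta^2$:
$$\rho_d\le(8\Delta^2)^{F_{d-3}}(19440\Delta^3)^{F_{d-2}}\le(27\Delta)^{2F_{d-3}+3F_{d-2}}=(27\Delta)^{F_{d+1}}.\qquad∎$$

## 5. Proof of Theorem B

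For rings that are not Cohen–Macaulay we need an effective Artin–Rees bound for syzygies, of the kind studied qualitatively in [EH].

**Proposition 5.1.** *Let $(R,\mathfrak q)$ be a regular local ring with regular parameters $x_1,\dots,x_d$. Let $E$ be a finitely generated module such that*
$$\ell\,H_1(x_1,\dots,x_{i-1},x_i^n;E)\le b\qquad(1\le i\le d,\ n\ge1).$$
*Put $\alpha=2^{d^2}b$. Then $\operatorname{Tor}^R_i(E,R/\mathfrak q^{n+\alpha})\to\operatorname{Tor}^R_i(E,R/\mathfrak q^n)$ is zero for all $i,n\ge1$.*

*Proof.* Let $\mathcal R=\bigoplus_{n\in\mathbb Z}\mathfrak q^nt^n$, and put $u=t^{-1}$ and $X_j=x_jt$. Let $T_i(E)$ be the $u$-power torsion submodule of $H_i(E)=\operatorname{Tor}_i^R(E,\mathcal R)$. Since $\mathcal R[u^{-1}]$ is $R$-flat, $T_i(E)=H_i(E)$ for $i\ge1$, and
$$T_i(E)=\bigoplus_n\operatorname{Tor}^R_{i+1}(E,R/\mathfrak q^n)\qquad(i\ge0).$$
Here $u$ acts by the natural maps. Let $\alpha(E)$ be the least exponent such that $u^{\alpha(E)}$ kills every $T_i(E)$. We prove $\alpha(E)\le2^{d^2}b$ by induction on $d$. For $d=0$ we have $\alpha(E)=0$.

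**Removing finite length.** The value of $\alpha$ on an extension is at most the sum of its values on the two ends. Also $\alpha(R/\mathfrak q)\le1$. Indeed, the Koszul differential of $(x_j)=(uX_j)$ on $\mathcal R$ is $u$ times that of the regular sequence $(X_j)$, and $\mathcal R/(X_1,\dots,X_d)$ has no $u$-torsion.

The hypothesis for $i=1$ gives $\ell(H^0_{\mathfrak q}(E))\le b$. So $E'=E/H^0_{\mathfrak q}(E)$ satisfies the hypothesis with $2b$, and $\alpha(E)\le b+\alpha(E')$. Assume $E'\ne0$, and write $H_i=H_i(E')$ and $T_i=T_i(E')$.

**Making the first parameter generic.** Extend scalars to $R[\epsilon_2,\dots,\epsilon_d]$ localized at the extension of $\mathfrak q$. This does not change $\alpha(E')$. Put $x=x_1+\sum_{j\ge2}\epsilon_jx_j$ and $X=xt$. Associated primes of extended modules are extended. Hence $x$ is regular on $E'$. Likewise, for all $i$ and $\beta$, an associated prime of $H_i/u^\beta T_i$ containing $X$ contains every $X_j$.

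Replacing $x_1$ by $x$ does not increase the Koszul lengths. To see this, adjoin one indeterminate $\epsilon$ at a time. Let $C$ be the first Koszul homology of the deformed sequence over $R[\epsilon]_{(\mathfrak q,\epsilon)}$. Then $C/\epsilon C$ embeds in the original first Koszul homology. So $\dim C\le1$, and by the associativity formula $\ell(C_{\mathfrak qR[\epsilon]})\le\ell(C/\epsilon C)$.

Thus induction applies to $E'/xE'$ over $R/(x)$, with constant $2b$. Put $\beta=\alpha(E'/xE')$, computed over $R/(x)$. We claim that
$$\alpha(E')\le2^{d-1}\beta.\tag{10}$$

**The support of $u^\beta T_i$.** Tensor a minimal free resolution of $E'$ with $\mathcal R$. This gives a free complex $C_\bullet$ of length $\le d-1$, with homology $H_i$. The complex $C_\bullet/XC_\bullet$ is the corresponding complex for $E'/xE'$, and its $i$th homology contains $H_i/XH_i$. Therefore $U:=u^\beta T_i\subseteq XH_i$.

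It follows that $U/XU$ is a quotient of $0:_{H_i/U}X$, so it is killed by a power of $(X_1,\dots,X_d)$. Since $U$ is killed by a power of $u$, its support has dimension at most one in $\operatorname{Spec}\mathcal R/u\mathcal R=\mathbb A^d$. Hence $\mathfrak a=\operatorname{ann}U$ has grade at least $d$.

**Proof of (10).** We use Roberts's annihilator form of the acyclicity argument [Ro]. Put $b_j=2^{d-1-j}\beta$. Fix $i\le d-1$, and assume by descending induction that $u^{b_j}H_j=0$ for $i<j\le d-1$. Let $B_j\subseteq C_j$ be the boundaries, and put $Q_j=C_j/B_j$. Consider
$$0\to B_j\to C_j\to Q_j\to0,\qquad0\to H_{j+1}\to Q_{j+1}\to B_j\to0.$$
For $l<d$ they give an injection $H^l_{\mathfrak a}(Q_j)\hookrightarrow H^{l+1}_{\mathfrak a}(B_j)$ and an exact sequence
$$H^{l+1}_{\mathfrak a}(Q_{j+1})\to H^{l+1}_{\mathfrak a}(B_j)\to H^{l+2}_{\mathfrak a}(H_{j+1}).$$
Take $l=j-i$, and descend from $j=d-1$, where $Q_j$ is free. We find that $u^{b_{i+1}+\dots+b_{d-1}}$ kills $H^0_{\mathfrak a}(Q_i)$, which contains $U$. Since $\beta+b_{i+1}+\dots+b_{d-1}=b_i$, we get $u^{b_i}T_i=0$. This proves (10).

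For $d=1$ we have $\beta=0$, so $\alpha(E)\le b$. For $d\ge2$,
$$\alpha(E)\le b+2^{d-1}2^{(d-1)^2}\cdot2b\le2^{d^2}b.\qquad∎$$

**Proof of Theorem B.** Take $x_1,\dots,x_d$ as in Section 2. Apply Koszul homology successively to the sequences $0\to H^0_{\mathfrak m}(A_k)\to A_k\to B_k\to0$, using that $x_{d-k+1}$ is regular on $B_k$. The finite length term contributes at most $2^dw_k$ to each homology module, and at most $w_k$ to $H_0$. By (3),
$$\ell(A/(x_1,\dots,x_d))\le D,\qquad\ell\,H_j(x_1,\dots,x_{i-1},x_i^n;A)\le2^dD\quad(j\ge1).\tag{11}$$

Put $r=dD$. By (2) and (11),
$$\ell(\mathfrak m^r/\mathfrak m^{r+1})\le\ell\big(A/((x_1)+(x_2,\dots,x_d)^{r+1})\big)\le D\binom{r+d-1}{d-1}<\binom{r+d}d.$$
By the Eakin–Sathaye theorem [ES], this inequality implies $\mathfrak m^r=(y_1,\dots,y_d)\mathfrak m^{r-1}$ for some $y_i\in\mathfrak m$. The condition is open in $(\mathfrak m/\mathfrak m^2)^d$. We may therefore choose our successively generic $x_i$ to satisfy it as well.

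Let $k$ be a coefficient field of $\widehat A$. Then $\widehat A$ is finite over the power series ring $R=k[[x_1,\dots,x_d]]$. Write its minimal free resolution as exact sequences
$$0\to Z_{i+1}\to L_i\to Z_i\to0,\qquad Z_0=\widehat A,\quad Z_{d+1}=0.$$
Put
$$\alpha=2^{d^2+d}D,\qquad\Delta=2\alpha,\qquad\Omega=(27\Delta)^{F_{d+1}}.$$
By (11), $\operatorname{rank}L_i\le\Delta$. Since $\operatorname{Tor}^R_{i+1}(\widehat A,R/\mathfrak q^j)=(Z_{i+1}\cap\mathfrak q^jL_i)/\mathfrak q^jZ_{i+1}$, Proposition 5.1 gives
$$Z_{i+1}\cap\mathfrak q^{j+\alpha}L_i\subseteq\mathfrak q^jZ_{i+1}\qquad(j\ge0).\tag{12}$$

Suppose $\mathfrak q^\Delta Z_i\subseteq E\subseteq\mathfrak q^\alpha Z_i$, and let $N$ be the preimage of $E$ in $L_i$. Then $\mathfrak q^\Delta L_i\subseteq N\subseteq Z_{i+1}+\mathfrak q^\alpha L_i$. By (12), $Z_{i+1}\cap\mathfrak q^jN=\mathfrak q^jZ_{i+1}$. Thus
$$0\to\operatorname{gr}Z_{i+1}\to\operatorname{gr}N\to\operatorname{gr}E\to0$$
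is exact, and Proposition 4.1 gives
$$\operatorname{reg}\operatorname{gr}E\le\max\{\Omega,\operatorname{reg}\operatorname{gr}Z_{i+1}\}.$$

First take $E=\mathfrak q^\alpha Z_i$, for which $\operatorname{gr}E=(\operatorname{gr}Z_i)_{\ge\alpha}(\alpha)$. Descending induction gives $\operatorname{reg}\operatorname{gr}Z_1\le\Omega+d\alpha$.

Next take $i=0$ and $E=\mathfrak m^{r+\alpha}\widehat A=\mathfrak q^\alpha\mathfrak m^r\widehat A$, for which $\operatorname{gr}E=G_{\ge r+\alpha}(r+\alpha)$. Since $G$ is finite over $S$, its regularity can be computed over $S$. Hence
$$\operatorname{reg}G\le\Omega+r+(d+1)\alpha\le(28\Delta)^{F_{d+1}}\le\big(2^{d^2+d+6}D\big)^{F_{d+1}}.$$

If $A$ is Cohen–Macaulay, then $\widehat A$ is $R$-free of rank $e$. Apply Proposition 4.1 directly to $\mathfrak m^r\widehat A$, with $\Delta=r=de$. This gives $\operatorname{reg}G\le de+(27de)^{F_{d+1}}\le(28de)^{F_{d+1}}$. ∎

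## 6. Proof of Theorem C

We use commutative rewriting in the manner of Mayr–Meyer [MM] and Yap [Y], and pass to syzygies as in [BS]. The examples of Caviglia [Ca] and Chardin–Fall [CF] suggested the counting device below. Two of the counters will not contribute to the dimension: one becomes a nilpotent element, and the other becomes the Rees parameter.

### Rewriting systems

A *system* consists of finitely many states, variables called counters, and rules
$$p\,\mu\nu^K\leftrightarrow q\,\mu'\nu'^K.$$
Here $p,q$ are states, $\mu,\nu,\mu',\nu'$ are fixed monomials in the counters, and $K$ is a parameter. A *configuration* is a state times a monomial. For each value $K\ge1$, the monomial multiples of the rules generate an equivalence relation on configurations.

**Lemma 6.1.** *Given a system $\Sigma$ and $c\ge2$, there is a system $\Sigma'$, with additional states and exactly $c$ additional counters, with the following property. Let $K\ge1$ and let $\omega$ be a configuration of $\Sigma$. The class of $\omega$ in $\Sigma'$ with parameter $K$ meets the old states exactly in its class in $\Sigma$ with parameter $K^c$. Throughout the former class, the new counters have exponents $\le cK$.*

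*Proof.* Add counters $y_0,\dots,y_{c-1}$. For each old rule $p\mu\nu^{K^c}\leftrightarrow q\mu'\nu'^{K^c}$, add three states $r,r',s$. Replace the rule by
$$\begin{aligned}
p\mu&\leftrightarrow r\,y_0^{cK},\\
r\,y_0\nu^K&\leftrightarrow r\,y_1,\\
r\,y_0y_i^K&\leftrightarrow r\,y_0^Ky_{i+1}\qquad(1\le i\le c-2),\\
r\,y_0^{(c-1)K}y_{c-1}^K&\leftrightarrow s,
\end{aligned}$$
together with the same rules for $q,\mu',\nu',r'$ in place of $p,\mu,\nu,r$.

In the class of $\omega$, the total $y$-degree is $cK$ in the states $r,r'$, and is zero in all other states. This proves the last assertion.

Every old move can be simulated. Apply the first rule. Then apply the second rule $K^{c-1}$ times, carrying by the third whenever possible. Finally apply the fourth. The exponent of $y_0$ stays at least $K$ in state $r$, so all these steps are available. This connects $p\mu\nu^{K^c}$ to $s$, and the other side is treated in the same way.

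Conversely, for a monomial $\gamma$ in the old counters, define
$$r\gamma\prod_iy_i^{a_i}\mapsto p\mu\gamma\,\nu^{\sum_{i\ge1}a_iK^i},\qquad s\gamma\mapsto p\mu\nu^{K^c}\gamma.$$
Treat $r'$ like $r$, using $q,\mu',\nu'$, and fix the old configurations. This map sends each new move in the class of $\omega$ to an equality or an old move. ∎

Write $d=c_1+\dots+c_v$ with $c_i\ge2$ and $\prod c_i=\kappa_d$, and put $L=N^{\kappa_d}$. Start with one state $o$, one counter $x$, and the rule $ox^K\leftrightarrow o$. Apply Lemma 6.1 with $c_1,\dots,c_v$ in turn, and give the final system the parameter $N$.

This system has $d+1$ counters. Its numbers of states and rules depend only on $d$, and its exponents are $O(N)$. Here and below, implied constants depend only on $d$. For $i\ge0$, the class of $ox^i$ has two properties:

* It meets the state $o$ exactly in $\{ox^j:j\equiv i\pmod L\}$.
* Two fixed counters $T,u$ from the last step have exponents less than $n:=dN+1$ throughout it.

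### A graded module of large regularity

Let $S$ be the standard graded polynomial ring over $k$ in the other $d-1$ counters and a new variable $h$. Put $\Lambda=S[T,u]$, with $\deg T=1$ and $\deg u=-1$. Let $\Lambda^p$ be free on the states, all placed in degree zero.

Choose a positive integer $a=O(N)$ at least as large as the degree of each side of each rule. Multiply each side by the power of $h$ that makes its degree $a$. Taking differences gives elements $g_l\in\Lambda^p$ of degree $a$. Put
$$M_1=\Lambda^p\Big/\Big((T^n,u^n)\Lambda^p+\sum_l\Lambda g_l\Big),\qquad M_2=M_1/\Lambda h^ao.$$
Let $\mathfrak a$ be the annihilator of $h^ao\in M_1$. We have an exact sequence of finitely generated graded $S$-modules
$$0\to(\Lambda/\mathfrak a)(-a)\to M_1\to M_2\to0.\tag{13}$$

For $f\in\Lambda$, let $\bar f\in k[x,h]$ be obtained by setting all other variables to zero. Since $ox^L$ is equivalent to $o$, the ideal $\mathfrak a$ contains $h^j(x^L-h^L)$ for large $j$. So its image in $k[x,h]$ is nonzero.

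Now set $h=1$ and sum the coefficients of the configurations in the class of $ox^i$. This linear functional kills all relations of $M_1$, by the second property above. By the first property, $x^L-1$ therefore divides $\bar f(x,1)$ for every $f\in\mathfrak a$.

Consequently a homogeneous $f\in\mathfrak a$ with $\bar f\ne0$ has degree at least $L$. So $\mathfrak a/(T^n,u^n)$ needs an $S$-generator of degree at least $L$. The free $S$-module $\Lambda/(T^n,u^n)$ has regularity $n-1$, and $L\ge N^2$. For large $N$ it follows that $\operatorname{reg}\Lambda/\mathfrak a\ge L-1$.

By (13), one of $M_1,M_2$ has regularity at least $L-1$. Call it $M$. It is a quotient of $(\Lambda/(T^n,u^n))^p$ by relations $g_1,\dots,g_m$ of degree $a$, where $p,m=O(1)$.

### The local ring

Let $R$ be the completion of $S$ at the origin. Let $Q=R[[t]]$, with maximal ideal $\mathfrak n$, and put $V=(Q/t^n)^p$. From now on $\operatorname{gr}$ refers to $\mathfrak n$.

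Setting $T=t$ and $u=1$ in $g_l$ gives $f_l\in\mathfrak n^aV$. For $j\in\mathbb Z$ put
$$V_j=\mathfrak n^{j+n}V+\sum_l\mathfrak n^{j-a}f_l.$$
Comparing monomial bases identifies $\bigoplus_j\mathfrak n^jV/\mathfrak n^{j+n}V$ with $(\Lambda/(T^n,u^n))^p$. Hence $M=\bigoplus_j\mathfrak n^jV/V_j$.

Let $\Gamma=\bigoplus V_j/V_{j+1}$ and $Y=\bigoplus\mathfrak n^jV/V_{j+1}$. The exact sequences
$$0\to\Gamma\to Y\to M\to0,\qquad0\to M(1)\to Y\to\operatorname{gr}V\to0$$
give
$$\operatorname{reg}M\le\max\{\operatorname{reg}M-1,\ n-1,\ \operatorname{reg}\Gamma-1\}.$$
So $\operatorname{reg}\Gamma\ge L$ for large $N$.

Put $w=n+a$, and define
$$E=\Big(V\oplus\bigoplus_{l=1}^mQv_l\Big)\Big/\sum_lQ\,(t^wv_l-f_l).$$
There is an exact sequence $0\to V\to E\to(Q/t^w)^m\to0$. Thus $E$ is $R$-free of rank $np+wm=O(N)$, and $t^{n+w}E=0$.

Since $\mathfrak n^{j+n}:t^w=\mathfrak n^{j-a}$, we have $V\cap\mathfrak n^{j+n}E=V_j$. This gives an exact sequence
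$$0\to\Gamma(-n)\to\operatorname{gr}E\to(S[T]/T^w)^m\to0.$$
The last module has regularity $w-1=O(N)$. So $\operatorname{reg}\operatorname{gr}E\ge L$ for large $N$.

Finally form the trivial extensions
$$A'=(Q/t^{n+w})\ltimes E,\qquad A=A'\ltimes\operatorname{Hom}_R(A',R).$$
Both are complete local rings that are $R$-free of rank $O(N)$. So they are Cohen–Macaulay of dimension $d$ and multiplicity $O(N)$. The ring $A$ is Gorenstein, being the trivial extension of $A'$ by its canonical module [BH, Theorem 3.3.6].

The tangent cone of a trivial extension $B\ltimes W$ is $\operatorname{gr}_{\mathfrak m_B}B\oplus(\operatorname{gr}_{\mathfrak m_B}W)(-1)$. Hence $(\operatorname{gr}E)(-1)$ is an $S$-direct summand of the tangent cone $G$ of $A$. Therefore $\operatorname{reg}G\ge L=N^{\kappa_d}$. ∎
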